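\documentclass[a4paper]{article}
\usepackage[top=0.8in,bottom=0.8in,left=1in,right=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\M}{\mathbf M}\newcommand{\G}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\Q}{\mathbb Q}\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\br}{\mathbf r}\newcommand{\wt}{\mathrm w}
\newcommand{\xa}{\mathtt a}\newcommand{\xb}{\mathtt b}
\newcommand{\xA}{\mathtt A}\newcommand{\xB}{\mathtt B}\newcommand{\xF}{\mathtt F}
\newcommand{\co}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cyl}{Cyl}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\title{The infinite FK random map and its phase diagram}
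\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study random planar maps with $n$ edges carrying a Fortuin--Kasteleyn (FK) configuration, with cluster weight $q$, edge weight $\nu$ and vertex weight $s$. Chen proved that they converge locally when the weights are self-dual. We prove convergence for all $q,\nu,s>0$. The limit is one-ended and recurrent, and different parameters give mutually singular laws. We also determine exactly when the limit has an infinite primal or dual cluster. For $q\le4$ the two percolating phases are separated by an explicit surface. For $q>4$ they are separated by a region with non-empty interior in which all clusters are finite. In both percolating phases the partition function has the pure gravity exponent $-5/2$.
\end{abstract}

\noindent\textbf{Keywords.} Fortuin--Kasteleyn percolation, random planar maps, local limits, hamburger-cheeseburger bijection, phase transition, recurrence.

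\medskip\noindent\textbf{Mathematics Subject Classification (2020).} 60K35, 60D05, 05A16, 05C81.

\section{Introduction}

\paragraph{Planar maps.}
Our maps are planar, may have loops and multiple edges, and are rooted at a corner. As in \cite{Che}, a \emph{subgraph-rooted map} is a pair $(\M,\G)$, where $\G$ consists of all the vertices of the map $\M$ and some of its edges, called \emph{open}. The dual pair $(\M^\dagger,\G^\dagger)$ consists of the dual map and the duals of the closed edges. The components of $\G$ and $\G^\dagger$ are the \emph{primal} and \emph{dual clusters}. The letters $v,f,e,c$ count vertices, faces, edges and components.

\paragraph{Local limit.}
Two subgraph-rooted maps are at distance at most $2^{-r}$ if their balls of radius $r$ about the root vertex agree, including the states of the edges. Local limits are limits in law in the completion for this distance. Since the construction of the uniform infinite triangulation \cite{AS}, such limits have been found for many models, including Ising triangulations at every temperature \cite{AMS}.

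\paragraph{FK random map.}
Fix $q,\nu,s>0$. The \emph{FK random map} with $n$ edges has law
\[
\Q_n(\M,\G)\ \propto\ q^{c(\G)}\,\nu^{e(\G)}\,s^{v(\M)} .
\]
Given $\M$, the subgraph $\G$ is a random-cluster configuration with edge parameter $\nu/(1+\nu)$. The law is self-dual when $\nu=\sqrt q$ and $s=1/\sqrt q$. In that case Chen \cite[Theorem 1]{Che}, following Sheffield \cite{She}, proved local convergence, one-endedness, recurrence, and mutual singularity in $q$. Our main result removes the assumption of self-duality.

\begin{thm}\label{main}
For all $q,\nu,s>0$, the laws $\Q_n$ converge locally to a law $\Q_\infty$. If $(\M,\G)$ has law $\Q_\infty$, then
\begin{itemize}
\item $(\M^\dagger,\G^\dagger)$ has the limit law with parameters $(q,\,q/\nu,\,1/(qs))$;
\item almost surely, $\M$ is one-ended and recurrent;
\item the laws of $(\M,\G)$ for distinct triples $(q,\nu,s)$ are mutually singular. So are the laws of $\M$, except that for $q=1$ the law of $\M$ does not depend on $\nu$.
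\end{itemize}
\end{thm}

To describe the phases, define positive numbers $t_1,t_2,\kappa_1,\kappa_2$ by
\begin{equation}\label{param}
\frac{t_1}{t_2}=\frac{\nu}{\sqrt q},\qquad t_1^2+\sqrt q\,t_1t_2+t_2^2=1,\qquad
\frac{\kappa_1}{\kappa_2}=\frac{qs}{\nu},\qquad \kappa_1+\kappa_2=1,
\end{equation}
and put $\phi=\kappa_1+t_1^2-t_2^2$. Let $\mathcal C_1$ be the circle $|y|=t_1$ and $\mathcal C_2$ the circle $|y-1|=t_2$. Let $\Omega$ be the part of the upper half-plane $\HH$ outside both circles, and let $\Phi:\Omega\to\HH$ be the conformal map with $\Phi(y)=y+O(1/y)$ at infinity. It sends the two circular arcs of $\partial\Omega$ to two real intervals. Let $\phi_-$ be the right end of the first and $\phi_+$ the left end of the second. Since $(t_1+t_2)^2=1+(2-\sqrt q)t_1t_2$, we have $\phi_-=\phi_+$ if $q\le4$ and $\phi_-<\phi_+$ if $q>4$.

\begin{thm}\label{phases}
The following holds $\Q_\infty$-almost surely.
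\begin{itemize}
\item If $\phi<\phi_-$, exactly one primal cluster is infinite and all dual clusters are finite.
\item If $\phi>\phi_+$, exactly one dual cluster is infinite and all primal clusters are finite.
\item If $\phi_-\le\phi\le\phi_+$, all clusters are finite, and $(\M,\G)$ is encoded by a word with i.i.d.\ letters.
\end{itemize}
In the first two cases the normalizing constant of $\Q_n$ is asymptotic to $K\gamma^n n^{-5/2}$, for some $K,\gamma>0$.
\end{thm}

Most probabilistic work on FK maps concerns the self-dual point. There, loop exponents were found in \cite{BLR,BD}, and scaling limits were obtained in \cite{She,Fen,DHPW} and announced in \cite{OAI}. The closest result away from that point is due to Berestycki and Da Silva \cite{BD}. For $q<4$ and $s=1/\sqrt q$, they prove exponential decay of cluster perimeters for maps of unconstrained size, in a range of weights dominated by the self-dual ones. They suggest that there may be no canonical local limit away from self-duality. Theorem~\ref{main} shows that there is one.

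On the enumerative side, the generating function is differentially algebraic \cite{BB17}, and algebraic for special values of $q$ \cite{BB11}. Borot, Bouttier and Guitter \cite{BBG} located the non-generic critical points for $q<4$, under an analytic ansatz discussed in \cite{BD}. So the new content of Theorem~\ref{phases} for $q<4$ is that the critical surface is the percolation threshold of an infinite-volume limit. An intermediate phase at large $q$ was predicted in physics \cite{ATW}. We do not treat the degenerate values $q\in\{0,\infty\}$, whose self-dual versions are in \cite{Che}.

We use Sheffield's bijection and his large deviation argument \cite{She,Che}, the gasket decomposition \cite{BBG}, peeling along loops \cite{Bud}, and the link between boundary partition functions and hitting times found in \cite{BD,DHPW}. The proof rests on a dichotomy. For all parameters, the finite map is encoded by an i.i.d.\ word conditioned to reduce to the empty word. If this conditioning has subexponential cost, the limit is the unconditioned word. If the cost is exponential, a quadratic identity forces exactly one of the two kinds of clusters to be a generic critical Boltzmann map, and singularity analysis applies.

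Section~\ref{s:more} normalizes the weights and makes Theorem~\ref{phases} explicit. Sections~\ref{s:words} and~\ref{s:gf} treat the two sides of the dichotomy. Theorems~\ref{main} and~\ref{phases} are proved in Sections~\ref{s:main} and~\ref{s:phases}. Throughout, $K$ denotes positive constants that may depend on $(q,\nu,s)$ and may change from line to line.

\section{More on the FK random map}\label{s:more}

The number of loops separating $\G$ from $\G^\dagger$ is $\ell=e(\G)+2c(\G)-v(\M)$. Put $u_i=t_i\kappa_i$. By Euler's formula, $\Q_n$ is proportional to
\[
\wt(\M,\G)=\sqrt q^{\,\ell-1}\,t_1^{e(\G)}\,t_2^{e(\G^\dagger)}\,u_1^{v(\M)-1}\,u_2^{f(\M)-1}.
\]
Duality exchanges the indices $1$ and $2$, which we call \emph{colours}. It therefore maps $(q,\nu,s)$ to $(q,q/\nu,1/(qs))$, and $(\phi,\phi_-,\phi_+)$ to $(1-\phi,1-\phi_+,1-\phi_-)$.

Let $Z_n$ be the total weight of the maps with $n$ edges, and let $z_c$ be the radius of convergence of $Z(z)=\sum_n Z_nz^n$. The weight is multiplicative when one map is inserted in the root corner of another. Hence $Z_{m+n}\ge Z_mZ_n$, and $Z_n^{1/n}\to1/z_c$. We also set
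\[
x_*=t_1^2+\tfrac12\sqrt q\,t_1t_2=\tfrac12(1+t_1^2-t_2^2)\in(0,1).
\]
The phase diagram takes the following three forms.

\paragraph{$\mathbf{q<4}$:}
Write $\sqrt q=2\cos\pi\vartheta$ with $0<\vartheta<1/2$. The circles meet at a point $x_*+ih\in\HH$. The triangle with vertices $0$, $1$, $x_*+ih$ has angles $\alpha_1$ at $0$ and $\alpha_2$ at $1$, with $\alpha_1+\alpha_2=\pi\vartheta$. The substitution $y=x_*+h\cot w$ turns $\Omega$ into the half-strip $-\alpha_1<2\Re w<\alpha_2$, $\Im w<0$, and gives
\[
\Phi=\phi_\pm+\frac h\vartheta\Big(\cot\frac w\vartheta-\cot\frac{w-\alpha_2}\vartheta\Big),
\qquad \phi_\pm=x_*-\frac h\vartheta\cot\frac{\alpha_2}\vartheta .
\]
With $\psi(\alpha)=\cot\alpha-\vartheta^{-1}\cot(\alpha/\vartheta)$, the critical surface $\phi=\phi_\pm$ is therefore
\[
\frac{\nu}{\sqrt q}=\frac{\sin\alpha_2}{\sin\alpha_1},\qquad
\frac{qs}{\nu}=\frac{\psi(\alpha_2)}{\psi(\alpha_1)},\qquad \alpha_1+\alpha_2=\pi\vartheta .
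\]
The function $\psi$ has non-negative Taylor coefficients and increases from $0$ to $\infty$ on $(0,\pi\vartheta)$. So along this surface $s$ increases from $0$ to $\infty$ with $\nu$. Thus there is a threshold $\nu_c(q,s)$ such that $\G$ percolates exactly when $\nu>\nu_c$, and $\G^\dagger$ exactly when $\nu<\nu_c$. For $s=1/\sqrt q$ we get $\nu_c=\sqrt q$. For $q=2$ and $s=1$ we get $1+\nu_c=(3+\sqrt5)/2$, the Ising critical point of \cite{BB11}.

\paragraph{$\mathbf{q=4}$:}
The circles are tangent. The same computation with $y=t_1+1/w$ gives the critical relation $\kappa_1=t_2(1-\pi t_1\cot\pi t_1)$.

\paragraph{$\mathbf{q>4}$:}
At the self-dual point, symmetry gives $\phi_-<\phi=1/2<\phi_+$. These inequalities persist nearby. So there is a whole interval of temperatures with no infinite cluster of either kind.

\section{Local limit of random words}\label{s:words}

\subsection{The bijection}
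Words are written with the \emph{burgers} $\xa,\xb$ and the \emph{orders} $\xA,\xB,\xF$. The order $\xA$ accepts $\xa$, the order $\xB$ accepts $\xb$, and $\xF$ accepts both. Reading from the left, each order is matched with the latest unmatched burger that it accepts. Whether two letters are matched depends only on them and the letters in between, so matching makes sense in infinite words. The \emph{reduction} of a word is formed by its unmatched letters. Place the letters on a line. Join each $\xa$ to its match by an arch above the line, and each $\xb$ to its match by an arch below. We use the following facts from \cite[Section 4]{She} and \cite[Section 4]{Che}. They involve no probability.

\begin{itemize}
\item[(H1)] Words of length $2n$ with empty reduction are in bijection with subgraph-rooted maps with $n$ edges. The vertices are the regions above the line and the faces are the regions below. The corners are the intervals between letters, and the two unbounded intervals together form the root corner. The edges are the arches: an upper arch joins the two regions that it separates, and a lower arch joins the regions above its two ends. The open edges are the arches $\xa\xA$ and $\xb\xF$. The word has $\ell-1$ letters $\xF$.
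\item[(H2)] Let $\mathcal W_\infty$ be the set of bi-infinite words in which every letter is matched, and every left half-line has infinitely many $\xa$ and infinitely many $\xb$ in its reduction. For $w\in\mathcal W_\infty$ the same rules, with the root between positions $-1$ and $0$, define a one-ended map $\Psi(w)$ with finite vertex and face degrees. If finite words with empty reduction converge letter by letter to $w$, then their maps, rooted at that same position, converge locally to $\Psi(w)$.
\end{itemize}

Let $X=(X_j)_{j\in\mathbb Z}$ be i.i.d.\ with law
\[
\theta(\xa)=\frac{\kappa_1}2,\quad\theta(\xb)=\frac{\kappa_2}2,\quad
\theta(\xA)=\frac{t_1^2}2,\quad\theta(\xB)=\frac{t_2^2}2,\quad\theta(\xF)=\frac{\sqrt q\,t_1t_2}2 .
\]
The arches $\xa\xA$, $\xa\xF$, $\xb\xB$, $\xb\xF$ then have weights $\frac14u_1t_1$, $\frac14\sqrt q\,u_1t_2$, $\frac14u_2t_2$, $\frac14\sqrt q\,u_2t_1$. By (H1), the word that encodes $(\M,\G)$ has probability $4^{-n}\wt(\M,\G)$. Hence
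\begin{equation}\label{empty}
\PP(X_{[0,2n)}\text{ has empty reduction})=4^{-n}Z_n ,
\end{equation}
and $z_c\ge1/4$. We call the parameters \emph{critical} if $z_c=1/4$.

Burgers have total probability $1/2$, so the number of burgers minus the number of orders is a simple random walk. Therefore the reduction of $X_{(-\infty,0)}$ almost surely contains a burger, and every $\xF$ in $X$ is matched. This holds for all parameters.

\subsection{The critical case}
\begin{prop}\label{crit}
If $z_c=1/4$, then $X\in\mathcal W_\infty$ almost surely, $\Q_n$ converges to the law of $\Psi(X)$, and $Z_n/Z_{n+1}\to z_c$. Moreover
\begin{equation}\label{balance}
\theta(\xa)=\theta(\xA)+\PP(X_0\text{ is an $\xF$ matched with an }\xa).
\end{equation}
\end{prop}

\begin{proof}
Condition $X_{[0,2n)}$ to have empty reduction and shift it by a uniform amount. Call the resulting law $\PP_n$. It encodes $\Q_n$, which is invariant under uniform re-rooting. Before conditioning, the frequency of a given finite pattern deviates from its mean by more than $\varepsilon$ with exponentially small probability. The event in \eqref{empty} has probability $e^{-o(n)}$. Hence $\PP_n$ converges locally to the law of $X$.

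A word with empty reduction has as many $\xa$ as orders matched with an $\xa$. Every $\xF$ in $X$ finds its match at finite distance, so this identity passes to the limit and gives \eqref{balance}. By stationarity, matched letters $\xa$ have the same density in $X$ as their matches. Together with \eqref{balance}, this shows that unmatched $\xa$ and unmatched $\xA$ have the same density. If this density were positive, ergodicity would give an unmatched $\xa$ to the left of an unmatched $\xA$, which is impossible. The same applies to $\xb$ and $\xB$, so all letters are matched.

Suppose that with positive probability the reduction of $X_{(-\infty,0)}$ has at most $j$ letters $\xa$. Following it by $j+1$ letters $\xA$ would leave an unmatched order. The same holds for $\xb$. So $X\in\mathcal W_\infty$, and (H2) gives the convergence of $\Q_n$. Finally, deleting an adjacent pair $\xa\xA$ shows that
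\[
\PP_n(w_0w_1=\xa\xA)=\frac{2n-1}{2n}\,u_1t_1\frac{Z_{n-1}}{Z_n},
\]
and the left side tends to $u_1t_1/4$.
\end{proof}

\section{Maps with a boundary}\label{s:gf}

\subsection{Tutte's equation and a quadratic identity}
To $(\M,\G)$ is associated a triangulation $\Delta$. Its vertices are the vertices and faces of $\M$. Its edges are the corners of $\M$, the edges of $\G$ (colour $1$) and the edges of $\G^\dagger$ (colour $2$). Each triangle has exactly one coloured side, its \emph{base}. The triangles crossed by a given loop form a \emph{ring}. Each side of a ring bounds a \emph{hole}. The \emph{type} of a hole is $(i,k)$ if it is bounded by $k$ bases of colour $i$.

A hole of type $(1,k)$ can be filled by any map whose root face has degree $k$ and is incident only to open edges. Let $F^{(1)}_k(z)$ be the sum of $u_1z^{e(\M)+1}\wt(\M,\G)$ over these maps, and define $F_k^{(2)}$ by duality. In $F^{(i)}_k$, a vertex of colour $j$ has weight $zu_j$, an edge of colour $j$ has weight $t_j$, and each ring inside the hole has weight $\sqrt q$. In particular $F_0^{(i)}=zu_i$.

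We may decompose a map along its root ring. We may also \emph{peel} a base of a hole, that is, reveal the base glued to it. This second base lies either on the same hole or on a new ring. The two operations give, for $k\ge1$,
\begin{align}
u_1u_2z^2Z(z)&=\sum_{m,l\ge0}\binom{m+l}mF^{(1)}_mF_l^{(2)},\label{root}\\
F^{(i)}_k&=t_i\sum_{j+j'=k-2}F^{(i)}_jF^{(i)}_{j'}
+t_i\sqrt q\sum_{m,l\ge0}\binom{m+l}mF^{(i)}_{k-1+m}F^{(3-i)}_l .\label{tutte}
\end{align}
This is the gasket decomposition of \cite{BBG}. Put
\[
W_i(x)=\sum_{k\ge0}\frac{F_k^{(i)}}{x^{k+1}},\qquad
\lambda(x)=\frac{W_1(x)}{t_1},\qquad \mu(x)=\frac{W_2(1-x)}{t_2},
\]
and $Q(\lambda,\mu)=t_1^2\lambda^2+\sqrt q\,t_1t_2\lambda\mu+t_2^2\mu^2$, so that $Q(1,1)=1$.

Each coefficient in $z$ of $W_1(x)W_2(1-x)$ is a rational function of $x$ that vanishes at infinity and has poles only at $0$ and $1$. It is therefore the sum of its two principal parts. For $i=1$, equation \eqref{tutte} says that $\sqrt q$ times the principal part at $0$ equals $x\lambda-z\kappa_1-t_1^2\lambda^2$. For $i=2$ it gives the principal part at $1$. Adding the two, we obtain
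\begin{equation}\label{quad}
Q(\lambda,\mu)-x\lambda-(1-x)\mu+z=0 .
\end{equation}
Identities of this kind are classical for the $O(n)$ model \cite{EK}.

\subsection{The one-cut solution}
Fix a colour $i$ and drop it from the notation. Let $U(0)=0$ and
\[
U'(x)=\sqrt q\,W_{3-i}(1-x)=\sum_{m\ge0} g_mx^m,\qquad V(x)=\frac{x^2}{2t}-U(x).
\]
By \eqref{tutte}, the cluster of the boundary is an ordinary map with weight $t$ per edge, $u=zu_i$ per vertex, and $g_m$ per inner face of degree $m+1$. For power series $h$ and $g$, write
\[
\co h_j=[\zeta^j]\,h(\zeta+S+R/\zeta),\qquad \Cyl(h,g)=\sum_{j\ge1}jR^j\co h_j\co g_j .
\]
The classical solution for such maps is as follows (see \cite[Chapter 3]{Eyn}, or \cite[Section 1.2]{BG} for the second form). Let $R,S$ be the formal power series solving
\begin{equation}\label{RS}
E_R:=tu+tR\co{U'}_1-R=0,\qquad E_S:=t\co{U'}_0-S=0 .
\end{equation}
Then $W(\zeta+S+R/\zeta)=\sum_{j\ge1}R^j\co{V'}_j\zeta^{-j}$. Equivalently,
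\begin{equation}\label{cut}
V'(x)-2W(x)=\Lambda(x)\sqrt{\sigma(x)},\qquad
\Lambda(x)=\frac1t-\int\frac{U'(x)-U'(y)}{x-y}\,\omega(dy).
\end{equation}
Here $\sigma(x)=(x-a)(x-b)$, where $a=S-2\sqrt R$ and $b=S+2\sqrt R$. The measure $\omega$ is the arcsine law on $[a,b]$, so that $\int h\,d\omega=\co h_0$.

Taking a residue in $\zeta$ and using $j\co h_j=\co{h'}_{j-1}-R\co{h'}_{j+1}$, we get
\begin{equation}\label{var}
F_k=\cF_k:=u\co{x^k}_0-\Cyl(x^k,V).
\end{equation}
Now regard $R,S$ as free variables. Since $\partial_S\co h_j=\co{h'}_j$ and $\partial_R\co h_j=\co{h'}_{j+1}$, the derivatives of $\Cyl$ telescope:
\[
\partial_S\Cyl(h,V)=R\big(\co{h'}_1\co{V'}_0+\co{h'}_0\co{V'}_1\big),\qquad
\partial_R\Cyl(h,V)=\co{h'}_0\co{V'}_0+R\co{h'}_1\co{V'}_1 .
\]
With $h=x^k$, this gives
\begin{equation}\label{stat}
t\,\partial_S\cF_k=\co{h'}_0E_R+R\co{h'}_1E_S,\qquad
t\,\partial_R\cF_k=\co{h'}_1E_R+\co{h'}_0E_S .
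\end{equation}
So $\cF_k$ is stationary in $(R,S)$ at a solution of \eqref{RS}.

For a pair of sequences $H=(H^{(1)},H^{(2)})$, let $U_i[H]$ be the series $U_i$ with $F$ replaced by $H$. Define
\[
\beta_k^{(i)}=u_i\co{x^k}_0,\qquad (\cL H)^{(i)}_k=\Cyl(x^k,U_i[H]),
\]
both computed with $R_i,S_i$. By stationarity, $\beta$ and $\cL$ are the derivatives of $F$ with respect to the weights of the boundary cluster. Thus $z\beta$ counts fillings with a marked vertex in that cluster. The matrix entry $\cL_{hh'}$ counts fillings of a hole of type $h$ in which one ring adjacent to that cluster is marked, and the hole beyond it has type $h'$ and is left empty. Writing a dot for $\partial_z$, we have
\begin{equation}\label{dot}
\dot F=\beta+\cL\dot F .
\end{equation}
All terms here, as well as $R_i$ and $S_i$, are power series in $z$ with non-negative coefficients. Finally, set
\[
D_1=x-\partial_\lambda Q(\lambda,\mu),\qquad D_2=1-x-\partial_\mu Q(\lambda,\mu),\qquad x_0=1-b_2 .
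\]
We call the interval $[b_1,x_0]$ the \emph{gap}.

\begin{lem}\label{sub}
Let $0<z<z_c$.
\begin{itemize}
\item[(a)] The series $R_i,S_i$ converge, $|a_i|<b_i$, and $b_1+b_2<1$.
\item[(b)] $\Lambda_i$ decreases on $[0,1-b_{3-i}]$, and $\Lambda_i\ge\Lambda_i(b_i)>0$ on $[a_i,b_i]$. Also $W_i(x)=\int\rho_i(dy)/(x-y)$, where $\rho_i$ has density $\frac1{2\pi}\Lambda_i\sqrt{|\sigma_i|}$ on $[a_i,b_i]$. In particular $\lambda$ decreases and $\mu$ increases on the gap.
\item[(c)] $\int(x_0-y)^{-3/2}\rho_1(dy)\le K$, uniformly in $z$.
\item[(d)] $D_1=t_1\Lambda_1\sqrt{\sigma_1}$ on the gap. At $x=x_0$ we have $D_2=0$, $\ \lambda-\mu<D_1|\lambda'|$ and $D_1\dot\lambda\le1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The series $F_k^{(i)}$ converge, and $\beta\le\dot F$ by \eqref{dot}. Taking $k=1,2$ shows that $S_i$ and $R_i$ converge. Since $S_i>0$, we have $|a_i|<b_i$. Differentiating \eqref{root} twice shows that
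\[
\sum_{m,l}\binom{m+l}m\beta_m^{(1)}\beta_l^{(2)}=u_1u_2\sum_{j\ge0}\iint(x+y)^j\,\omega_1(dx)\,\omega_2(dy)
\]
is finite. Hence $b_1+b_2\le1$. The inequality is strict because $b_i$ increases strictly with $z$.

(b) We have $F^{(i)}_k\le z\beta_k^{(i)}\le Kb_i^k$. So $U_i$ is analytic for $|x|<1-b_{3-i}$, and the formal identities above converge. The function $1/t-\Lambda$ has positive Taylor coefficients, which gives the monotonicity and the bound $\Lambda\ge\Lambda(b)$. At fixed $U$, the Jacobian of $(E_R,E_S)$ in $(R,S)$ is $J-\mathrm{Id}$, where
\[
J=t\begin{pmatrix}\co{U''}_0&R\co{U''}_1\\ \co{U''}_1&\co{U''}_0\end{pmatrix}
\quad\text{has eigenvalues}\quad t\big(\co{U''}_0\pm\sqrt R\co{U''}_1\big).
\]
The larger eigenvalue equals $1-t\Lambda(b)$, as one checks on monomials $U$. Differentiating \eqref{RS} in $z$ shows that $J$ maps the positive vector $(\dot R,\dot S)$ to a strictly smaller one. So $\Lambda(b)>0$. The formula for $\rho_i$ follows from \eqref{cut}.

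(c) The inequality $\Lambda_2(b_2)>0$ reads
\[
\sqrt q\iint\frac{\rho_1(dy)\,\omega_2(dy')}{(x_0-y)(1-y-y')}<\frac1{t_2}.
\]
Moreover $\int(1-y-y')^{-1}\omega_2(dy')=\sigma_2(1-y)^{-1/2}\ge(2(x_0-y))^{-1/2}$.

(d) By \eqref{cut}, $D_1=t_1\Lambda_1\sqrt{\sigma_1}$, and $D_2$ is the function $t_2\Lambda_2\sqrt{\sigma_2}$ evaluated at $1-x$. Differentiating \eqref{quad} in $x$ and in $z$ inside the gap gives
\[
\lambda-\mu=D_1|\lambda'|-D_2\mu',\qquad D_1\dot\lambda+D_2\dot\mu=1 .
\]
Let $x\uparrow x_0$. Then $D_2$ is eventually positive, $\dot\mu\ge0$, and $D_2\mu'\to\frac14\Lambda_2(b_2)^2(b_2-a_2)>0$.
\end{proof}

By monotone convergence, $R_i$, $S_i$ and $F_k^{(i)}$ also converge at $z_c$, where $b_1+b_2\le1$. There $W_i$ is still the Stieltjes transform of a positive measure $\rho_i$ on $[a_i,b_i]$, and \eqref{quad} still holds.

\subsection{The non-critical case}
Assume that $z_c>1/4$. With $d=\lambda-\mu$, equation \eqref{quad} can be written
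\[
\big(\mu+x_*d-\tfrac12\big)^2+z-\tfrac14+(x_*-x)d+(t_1^2-x_*^2)d^2=0 .
\]
On the gap this gives
\begin{equation}\label{sep}
|d|+d^2\ge z-\tfrac14 .
\end{equation}
By connectedness, $d$ has one sign on the gap for all $z\in(1/4,z_c)$. We call the parameters \emph{dual-dominated} if this sign is positive, and \emph{primal-dominated} otherwise. Duality exchanges the two cases, so we only study the first.

\begin{prop}\label{sing}
Assume that the parameters are dual-dominated. Then $b_1+b_2<1$ at $z_c$. Choose $x_i>b_i(z_c)$ with $x_1+x_2<1$, and let $\cB$ be the Banach space of pairs of sequences with norm $\sup_{i,k}|H_k^{(i)}|x_i^{-k}$. At $z_c$, the operator $\cL$ has spectral radius less than $1$ on $\cB$. The $\cB$-valued function $F$ is analytic in a disc of radius larger than $z_c$, slit along $[z_c,\infty)$, and
\begin{equation}\label{exp}
F(z)=F(z_c)-(z_c-z)\dot F(z_c)+(z_c-z)^{3/2}\,C+O(|z_c-z|^2).
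\end{equation}
Here $C_0^{(i)}=0$, $\ C_k^{(i)}>0$ for $k\ge1$, and $C^{(1)}=(\cL C)^{(1)}$.
\end{prop}

\begin{proof}
\emph{Step 1: the gap stays open.}
All constants are uniform for real $z<z_c$ close to $z_c$. Let $\varepsilon=x_0-b_1$. By \eqref{sep} and Lemma~\ref{sub}(d),
\begin{equation}\label{low}
D_1(x_0)\,|\lambda'(x_0)|\ge1/K .
\end{equation}
Lemma~\ref{sub}(c) gives $|\lambda'(x_0)|\le K\varepsilon^{-1/2}$, while $D_1(x_0)\le K\Lambda_1(b_1)\sqrt\varepsilon$. Hence $\Lambda_1(b_1)\ge1/K$. So the density of $\rho_1$ is at least $\sqrt{|\sigma_1|}/K$. Since $b_1-a_1$ is bounded below, the integral in Lemma~\ref{sub}(c) is then at least $\log(1/\varepsilon)/K$. Thus $\varepsilon\ge1/K$. Now $|\lambda'(x_0)|\le K$, so \eqref{low} gives $D_1(x_0)\ge1/K$. By Lemma~\ref{sub}(d),
\begin{equation}\label{bdd}
\dot\lambda(x_0)\le K .
\end{equation}

\emph{Step 2: $\cL$ is contracting.}
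Since $S_i$ is bounded below, $R^{j/2}\co{x^k}_j\le\int|x|^kd\omega\le K\co{x^k}_0$. If $U$ has non-negative coefficients, then by telescoping
\[
\sum_{j\ge1}jR^{j/2}\co U_j=\sqrt R\,\big(\co{U'}_0+\sqrt R\co{U'}_1\big)\le U'(b).
\]
Hence, for $H\ge0$,
\begin{equation}\label{Lbound}
(\cL H)^{(i)}\le K\,U_i[H]'(b_i)\,\beta^{(i)} .
\end{equation}
We have $U_2[\dot F]'(b_2)=\sqrt q\,t_1\dot\lambda(x_0)$. So \eqref{dot}, \eqref{bdd} and \eqref{Lbound} give $\dot F^{(2)}\le K\beta^{(2)}$. Since the gap stays open, $U_1[\dot F]'(b_1)\le K$, and therefore $\dot F^{(1)}\le K\beta^{(1)}$ too.

Let $z\uparrow z_c$. The vector $\dot F=\dot F(z_c)$ lies in $\cB$ and satisfies $\cL\dot F=\dot F-\beta\le(1-1/K)\dot F$. Also $|\cL H|\le K\|H\|\dot F$ for all $H\in\cB$, by \eqref{Lbound}. Hence $\|\cL^m\|$ decays exponentially. For complex $|z|\le z_c$, the entries of $\cL(z)$ are bounded in modulus by those of $\cL(z_c)$. So $\mathrm{Id}-\cL(z)$ is invertible on the closed disc.

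\emph{Step 3: reduction to four unknowns.}
Put $\br=(R_1,S_1,R_2,S_2)$. Equations \eqref{var} and \eqref{RS} read
\[
F=\cF(z,\br,F),\qquad E(z,\br,F)=0 .
\]
Both maps are affine in $F\in\cB$. They are analytic on the domain $|S_i|+2|R_i|^{1/2}<x_i$, because $U_i[F]$ is analytic for $|x|<1-x_{3-i}$. The linear part of $\cF$ is $\cL$. By Step 2, near any point $(z,\br(z))$ with $|z|\le z_c$ we can solve the first equation analytically, say $F=\hat F(z,\br)$. Let $\hat E(z,\br)=E(z,\br,\hat F(z,\br))$. By \eqref{stat},
\begin{equation}\label{flat}
\partial_\br\hat F=A(z,\br)\,\hat E
\end{equation}
for some analytic family of linear maps $A$. So on solutions $\partial_\br\hat F=0$ and $\partial_\br\hat E=\operatorname{diag}(J_1,J_2)-\mathrm{Id}$.

At $z_c$, the spectral radii of $J_1$ and $J_2$ are at most $1$. The series $\co{U_i''}_0$ has positive coefficients at $z$ and $z^2$. So for $|z|=z_c$ and $z\ne z_c$, both spectral radii are less than $1$. By the implicit function theorem, $\br$ and $F$ are analytic at such points.

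\emph{Step 4: the singularity at $z_c$.}
By Pringsheim's theorem and \eqref{root}, $F$ is singular at $z_c$. So $\partial_\br\hat E$ is not invertible there. By Step 1, $J_1$ has spectral radius $1-t_1\Lambda_1(b_1)<1$. Hence $J_2$ has the simple eigenvalue $1$. Let $\mathbf e,\mathbf e^*$ be positive right and left eigenvectors, extended by zero on the coordinates of colour $1$.

We have $\partial_z\hat F=(\mathrm{Id}-\cL)^{-1}\beta\ge0$, and $E$ increases with $F$. Therefore $\mathbf e^*\partial_z\hat E\ge\mathbf e^*\partial_zE>0$. Differentiating \eqref{flat} along $\mathbf e$ gives $\partial_\br^2\hat F(\mathbf e,\mathbf e)=0$. Therefore
\[
\mathbf e^*\partial_\br^2\hat E(\mathbf e,\mathbf e)=\mathbf e^*\partial_\br^2E(\mathbf e,\mathbf e)>0,
\]
where positivity holds because $E+\br$ has non-negative coefficients and is not affine in $S_2$. So near the singular point, $\{\hat E=0\}$ is a smooth analytic curve tangent to $\mathbf e$, along which $z$ has a non-degenerate maximum. Thus $\br$ and $F$ are analytic functions of $\sqrt{z_c-z}$, and
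\[
\br(z)=\br(z_c)-c_0\,\mathbf e\sqrt{z_c-z}+O(|z_c-z|)\qquad\text{with }c_0>0.
\]
By \eqref{dot}, $\dot F=(\mathrm{Id}-\cL)^{-1}\beta$, which is an analytic function of $\br$. Expanding and integrating gives \eqref{exp}, with
\[
C=\cL C+\tfrac23c_0\big(\partial_{\mathbf e}\beta+(\partial_{\mathbf e}\cL)\dot F\big).
\]
The last term vanishes in colour $1$ and for $k=0$. It is positive in colour $2$ for $k\ge1$. The stated properties of $C$ follow.
\end{proof}

The right side of \eqref{root} is a bounded bilinear form on $\cB$. So the transfer theorem \cite[Theorem VI.3]{FS} gives, in both non-critical cases,
\begin{equation}\label{Zn}
Z_n\sim K z_c^{-n}n^{-5/2}.
\end{equation}

\section{Proof of Theorem \ref{main}}\label{s:main}

By Proposition~\ref{crit} and \eqref{Zn}, $Z_n/Z_{n+1}\to z_c$ for all parameters.

\begin{lem}\label{deg}
Under $\Q_n$, the degrees of the root vertex and of the root face have exponential tails, uniformly in $n$.
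\end{lem}

\begin{proof}
Let $d$ be the degree of the root vertex. Replace this vertex by a star with $j$ open edges, rooted at its centre. Distribute the $d$ half-edges among the leaves in their original order. There are $\binom{d+j-1}{j-1}$ ways to do so, and the weight is multiplied by $(u_1t_1)^j$. Contracting the edges at the root undoes the operation. Hence
\[
\E\Big[\frac{d^{\,j-1}}{(j-1)!}\Big]\le\E\binom{d+j-1}{j-1}\le(u_1t_1)^{-j}\frac{Z_{n+j}}{Z_n}\le K^j .
\]
So $\E\,e^{d/2K}\le2K$. Faces are treated by duality.
\end{proof}

\paragraph{Convergence.}
The critical case is Proposition~\ref{crit}. By duality, we may assume that the parameters are dual-dominated. Explore $\Delta$ by revealing the root ring and then peeling one base at a time. Always peel a base whose triangle is closest to the root in the revealed part of the adjacency graph of the triangles. This graph has degree $3$, so its ball of radius $r$ is determined after a number of steps bounded in terms of $r$.

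Consider a possible outcome of the first $T$ steps, with holes of types $h_1,\dots,h_m$. Let $\mathrm v$ be the product of a factor $t_i$ for each peeled edge of colour $i$ and a factor $\sqrt q$ for each new ring. The probability of this outcome is
\[
\frac{\mathrm v\,[z^{n+2}]\prod_jF_{h_j}(z)}{u_1u_2Z_n}\ \longrightarrow\
\frac{\mathrm v}{\mathcal Z}\sum_{j=1}^mC_{h_j}\prod_{j'\ne j}F_{h_{j'}}(z_c),
\]
by \eqref{exp} and the transfer theorem. Here $\mathcal Z$ is the coefficient of $(z_c-z)^{3/2}$ in \eqref{root}. Taking the same coefficient in \eqref{tutte} gives
\begin{equation}\label{harm}
C^{(i)}_k=2t_i\sum_{j+j'=k-2}C^{(i)}_jF^{(i)}_{j'}
+t_i\sqrt q\sum_{m,l}\binom{m+l}m\Big(C^{(i)}_{k-1+m}F_l^{(3-i)}+F^{(i)}_{k-1+m}C_l^{(3-i)}\Big)
\end{equation}
at $z=z_c$. By \eqref{tutte}, \eqref{harm} and induction on $T$, the limit probabilities sum to $1$. So the first $T$ steps converge in total variation.

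The limit is a Markov chain with one \emph{distinguished} hole, which evolves according to the terms of \eqref{harm}. Since $C_0^{(i)}=0$, this hole never closes. The other holes receive independent Boltzmann fillings with weights $F_h(z_c)<\infty$, and these fillings are finite.

It follows that the adjacency graph of the triangles converges locally. By Lemma~\ref{deg}, the root vertex and the root face have finite degree in the limit. Moving the root to the next corner around a vertex, or around a face, preserves $\Q_n$. So all degrees are finite in the limit. Each ball of $(\M,\G)$ or of its dual is then determined by finitely many triangles. This proves the convergence. In all cases, the statement on duality is inherited from $\Q_n$.

\paragraph{One-endedness.}
In the critical case this is part of (H2). Otherwise, let $A$ be a finite set of vertices of $\M$, and let $A'$ consist of $A$ and the faces incident to it. After finitely many steps, all triangles incident to $A'$ are revealed and peeled. The content of the distinguished hole, with its boundary, is then a connected part of $\Delta\setminus A'$. It contains all but finitely many vertices. A path in $\Delta\setminus A'$ between two vertices of $\M$ can be rerouted along the faces that it visits, which gives a path in $\M\setminus A$. So $\M\setminus A$ has exactly one infinite component.

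\paragraph{Recurrence.}
Gurel-Gurevich and Nachmias \cite[Theorem 1.1]{GN} proved that a local limit of finite planar graphs, rooted proportionally to the degree, is almost surely recurrent if the degree of its root has an exponential tail. Lemma~\ref{deg} provides this hypothesis.

\paragraph{Mutual singularity.}
As in \cite{Che}, we measure frequencies along the random walk. Fix a finite map $\bH$. Let $\bH\cdot\M$ be obtained by inserting $\bH$ in the root corner of $\M$ and rooting at the first corner of the inserted piece. The map $\M\mapsto\bH\cdot\M$ is a homeomorphism onto a clopen set $\mathcal P_\bH$. The weight is multiplicative and $Z_n/Z_{n+1}\to z_c$. So for every Borel set $\mathcal A$ of maps,
\begin{equation}\label{insert}
\Q_\infty(\M\in\bH\cdot\mathcal A)=\varpi(\bH)\,\Q_\infty(\M\in\mathcal A),\qquad
\varpi(\bH)=z_c^{e(\bH)}\sum_{\G\subset\bH}\wt(\bH,\G).
\end{equation}

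Re-rooting $\M$ at the successive oriented edges of a simple random walk gives a stationary sequence. By Birkhoff's theorem, the frequency $\chi$ of $\mathcal P_\bH$ along this sequence exists, and $\E[\chi;\chi\in I]=\Q_\infty(\mathcal P_\bH\cap\{\chi\in I\})$ for all Borel sets $I$. By recurrence, the walk splits into i.i.d.\ excursions, so $\chi$ is a function of $\M$ by the zero-one law. Moreover $\chi(\bH\cdot\M)=\chi(\M)$. Indeed, erasing the steps in $\bH$ yields a walk on $\M$, and a walk on an infinite graph spends a vanishing fraction of its time in any finite set. Now \eqref{insert} gives $\E[\chi;\chi\in I]=\varpi(\bH)\,\Q_\infty(\chi\in I)$ for all $I$. So $\chi=\varpi(\bH)$ almost surely.

The same proof applies to subgraph-rooted $\bH$. The four such maps with one edge have frequencies $z_cu_1t_1$, $z_c\sqrt q\,u_1t_2$, $z_cu_2t_2$ and $z_c\sqrt q\,u_2t_1$. Their ratios determine $q/\nu$, $\nu$ and $s\nu$. This proves the claim for $(\M,\G)$.

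For $\M$ alone, put $\mathsf x=1+q/\nu$ and $\mathsf y=1+\nu$. In terms of the Tutte polynomial,
\[
\varpi(\bH)=(z_cu_1t_1)^{v(\bH)-1}(z_cu_2t_2)^{f(\bH)-1}\,T_\bH(\mathsf x,\mathsf y).
\]
Let $\varpi_0$ be its value on a single bridge and $\varpi_j$ its value on a cycle of length $j$. Then
\[
\frac{\varpi_2}{\varpi_0\varpi_1}=\frac1{\mathsf x}+\frac1{\mathsf y}=:\varsigma,\qquad
\frac{\varpi_3}{\varpi_0^2\varpi_1}=\varsigma+\frac{\varsigma-1}{\mathsf x},\qquad
\frac{\varpi_0}{\varpi_1}=s\nu\,\frac{\mathsf x}{\mathsf y}.
\]
We have $\varsigma=1$ if and only if $q=1$. If $q\ne1$, these three numbers determine $(q,\nu,s)$. If $q=1$, the last one equals $s$, and the law of $\M$ under $\Q_n$ is proportional to $s^{v(\M)}$. This completes the proof of Theorem~\ref{main}.

\section{Proof of Theorem \ref{phases}}\label{s:phases}

We first show that dual-dominated, primal-dominated and critical parameters satisfy $\phi>\phi_+$, $\ \phi<\phi_-$ and $\phi\in[\phi_-,\phi_+]$ respectively. The three cases are exhaustive, so this identifies them. We then describe the clusters. The last assertion of the theorem is \eqref{Zn}. Unless stated otherwise, $z=1/4$ in this section.

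\subsection{Two independent walks}
Read $X$ leftwards from position $-1$ and cut it into i.i.d.\ \emph{blocks}. A block is either one letter other than $\xF$, or the factor running from an $\xF$ back to its match. The blocks $\xa$, $\xA$ and $\xb\cdots\xF$ have colour $1$. They reduce to $\xa$ or to $\xA^j$ with $j\ge0$, and we assign them the step $-1$ or $j$ accordingly. The other blocks have colour $2$, with steps defined symmetrically. The colours and the two sequences of blocks are independent. This gives two independent random walks $Y^{(1)},Y^{(2)}$. Let $\tau_i$ be the hitting time of $-1$ by $Y^{(i)}$, and let $p$ be the probability of colour $1$.

We need two consequences of (H1). First, no open edge leaves the set of vertices under an arch $\xa\xF$. Indeed that arch is closed, and any lower arch with exactly one end under it ends at a $\xB$. A vertex under no such arch is joined to the root of a finite map by arches $\xa\xA$. Second, in a finite word, the edges incident to the root face are the outermost lower arches and the upper arches with an end outside all lower arches. These edges are all open exactly when the word is a concatenation of blocks of colour $1$. In that case the degree of the root face is the number of blocks.

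On the event $\tau_1=k+1$, the first $k$ blocks of colour $1$ therefore encode a map counted by $F_k^{(1)}$, and the next block is $\xa$. As in \cite{BD,DHPW} for the self-dual model, we obtain
\begin{equation}\label{dict}
\PP(\tau_1=k+1)=\frac2{t_1}F_k^{(1)}p^{-k-1},\qquad
\PP(\tau_1<\infty)=2\lambda(p),\qquad \PP(\tau_2<\infty)=2\mu(p).
\end{equation}
These series converge, so $p$ belongs to the gap. The reduction of $X_{(-\infty,0)}$ contains a burger, so $\min(\tau_1,\tau_2)<\infty$ almost surely. By independence,
\begin{equation}\label{max}
\max(\lambda(p),\mu(p))=\tfrac12 .
\end{equation}
In the critical case both hitting times are finite, and \eqref{balance} gives $p=2\theta(\xA)+\theta(\xF)$. So
\begin{equation}\label{critpt}
p=x_*,\qquad\lambda(x_*)=\mu(x_*)=\tfrac12 .
\end{equation}

\subsection{Location of the phases}
Put $\bar\lambda=\lambda-\frac12$, $\ \bar\mu=\mu-\frac12$ and $\xi=x-x_*$. Then \eqref{quad} becomes
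\begin{equation}\label{cone}
Q(\bar\lambda,\bar\mu)=\xi(\bar\lambda-\bar\mu).
\end{equation}
On $\HH$ we have $\Im\lambda<0<\Im\mu$, so $y(x)=\bar\mu/(\bar\mu-\bar\lambda)$ is holomorphic there. In terms of $y$, equation \eqref{cone} takes the two forms
\begin{equation}\label{jouk}
y+\frac{t_1^2}y=2x_*-\frac\xi{\bar\mu},\qquad
y-1+\frac{t_2^2}{y-1}=2x_*-2-\frac\xi{\bar\lambda}.
\end{equation}
The left sides are real exactly on $\RR\cup\mathcal C_1$ and $\RR\cup\mathcal C_2$ respectively. At infinity $\lambda\sim\kappa_1/4x$ and $\mu\sim-\kappa_2/4x$. So $y\sim2x$, and \eqref{jouk} gives
\begin{equation}\label{inf}
y=2\xi+\phi+O(1/x).
\end{equation}

Write $\mu(x)=\int\rho(dr)/(r-x)$, where $\rho$ is a positive measure on $[x_0,\infty)$. Suppose that $x_*\le x_0$ and $\bar\mu(x_*)\le0$. Then
\begin{equation}\label{herg}
\frac{\bar\mu(x)}\xi=\frac{\bar\mu(x_*)}\xi+\int\frac{\rho(dr)}{(r-x_*)(r-x)}
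\end{equation}
has positive imaginary part on $\HH$. By \eqref{jouk}, so does $y+t_1^2/y$. By connectedness and \eqref{inf}, it follows that
\begin{equation}\label{out}
\Im y>0\quad\text{and}\quad|y|>t_1\qquad\text{on }\HH .
\end{equation}

\paragraph{Critical parameters.}
By \eqref{critpt}, both \eqref{out} and its dual version hold. So $y$ maps $\HH$ into $\Omega$. At a real point $x<x_*$, the function $\bar\mu$ is analytic, real and non-zero. So $y$ is bounded near $x$, and its limit points lie in $\RR\cup\mathcal C_1$. At a real point $x>x_*$, they lie in $\RR\cup\mathcal C_2$. Thus $\Phi\circ y$ maps $\HH$ to $\HH$ and has real boundary values away from $x_*$. By the Herglotz representation and \eqref{inf},
\[
\Phi(y(x))=2\xi+\phi-A/\xi\qquad\text{for some }A\ge0.
\]
Along $x=x_*+i\varepsilon$, the real part of \eqref{herg} is bounded below by a positive constant. So $y$ stays bounded, and $A=0$. It follows that $\Phi^{-1}$ maps $(-\infty,\phi)$ into $\RR\cup\mathcal C_1$, which forces $\phi\le\phi_+$. By duality, $\phi\ge\phi_-$.

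\paragraph{Dual-dominated parameters.}
Now $1/4<z_c$, so Lemma~\ref{sub} applies. By continuity in $z$, we have $\lambda\ge\mu$ on the gap. Lemma~\ref{sub}(d) then gives $D_1(x_0)>0=D_2(x_0)$. If $\lambda(x_0)=\mu(x_0)$, both values equal $1/2$ by \eqref{quad}, and then $D_1+D_2=0$ at $x_0$. This is a contradiction, so $\lambda>\mu$ on the whole gap.

By \eqref{max}, $\bar\lambda(p)=0$. Hence $\bar\mu(x_0)<\bar\lambda(x_0)\le0$. It follows that $\bar\mu<0$ at every real point where $\bar\mu$ is real. The equation $D_2(x_0)=0$ reads $x_0-x_*=-\partial_\mu Q(\bar\lambda,\bar\mu)$, which is positive. So \eqref{out} holds.

The function $\lambda-\mu$ is continuous on $\overline\HH$ and does not vanish there. Indeed its imaginary part is negative inside the two cuts, it is positive on the gap, and $\lambda$ and $\mu$ have opposite signs on the two outer half-lines. So $y$ is continuous on $\overline\HH$. At each real point, $\bar\lambda$ or $\bar\mu$ is real. By \eqref{jouk}, $y(\RR)$ is therefore disjoint from $\Omega$. Hence $y:y^{-1}(\Omega)\to\Omega$ is proper, and it has degree one by \eqref{inf}. Define $g:\HH\to\HH$ by
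\[
g(w)=2\big(y^{-1}(\Phi^{-1}(w))-x_*\big).
\]
By \eqref{out}, $g$ has real boundary values on $(-\infty,\phi_+)$ and near $+\infty$. So
\[
g(w)=w-\phi+\int\frac{\eta(dr)}{r-w}
\]
for a finite positive measure $\eta$ on $[\phi_+,\infty)$. If $\eta$ were zero, then $y(\overline\HH)$ would equal $\overline\Omega$. But $y(p)=1\notin\overline\Omega$. So $\eta\ne0$, and
\[
\lim_{w\uparrow\phi_+}g(w)>\phi_+-\phi .
\]
It remains to see that this limit is at most $0$. By \eqref{jouk}, $\xi=-\bar\mu P(y)/y$, where $P(y)=y^2-2x_*y+t_1^2$. If $q\le4$, then $\Phi^{-1}(\phi_+)$ is a common point of the two circles. It is a root of $P$, and the limit is $0$. If $q>4$, then $\Phi^{-1}(\phi_+)=1-t_2$, and
\[
P(1-t_2)=2t_2^2\big(1-t_2-\tfrac12\sqrt q\,t_1\big)<0
\]
by \eqref{param}. At the limit point, $\bar\mu$ is then real and hence negative, so $\xi<0$. In both cases $\phi>\phi_+$. By duality, primal-dominated parameters satisfy $\phi<\phi_-$.

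\subsection{Infinite clusters}

\paragraph{Dual-dominated parameters.}
In this paragraph $z=z_c$. Consider the limit exploration of Section~\ref{s:main}. The distinguished hole changes colour when it passes to the far side of a new ring. Suppose that it has type $h$. By the combinatorial meaning of $\cL$, its next change of colour occurs and leads to type $h'$ with probability $\cL_{hh'}C_{h'}/C_h$. So there are at least $m$ more changes with probability $(\cL^mC)_h/C_h$, which tends to $0$ by Proposition~\ref{sing}. Since $C^{(1)}=(\cL C)^{(1)}$, a distinguished hole of colour $1$ almost surely changes colour.

Thus the distinguished hole eventually keeps colour $2$. From then on its boundary lies in a single dual cluster, which is infinite. Every other cluster meets only finitely many of the other holes, and so it is finite.

\paragraph{Critical parameters.}
By duality, it suffices to treat primal clusters. Call a letter $\xa$ \emph{exposed} if neither its own arch nor any arch above it is of type $\xa\xF$. Each vertex lies directly under the arch of some $\xa$. If that letter is not exposed, the cluster of the vertex is finite. So it suffices to show that exposed letters have density zero. Suppose instead that their density is positive.

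We first check that
\begin{equation}\label{half}
\E\sqrt{\tau_1}<\infty .
\end{equation}
If $x_0=x_*$, expand the integral of Lemma~\ref{sub}(c) in moments of $\rho_1$ and let $z\uparrow1/4$. This gives $\sum_k\sqrt k\,F_k^{(1)}x_*^{-k}<\infty$, which is \eqref{half} by \eqref{dict}. If $x_0>x_*$, then $\bar\mu=O(\xi)$ as $x\downarrow x_*$. So \eqref{cone} gives $\bar\lambda=O(\xi)$, and even $\E\tau_1<\infty$.

Let $T_L$ be the number of letters read when $Y^{(1)}$ first hits $-L$. The blocks of colour $1$ read by then form $L$ independent first passages. Blocks of colour $2$ contain no exposed letter. The number of exposed letters in one first passage is at most the number $N$ of vertices in the boundary cluster of the map that it encodes. As in \eqref{dict},
\[
\E[N;\tau_1=k+1]=\frac1{2t_1}\beta_k^{(1)}p^{-k-1}\le\frac K{\sqrt{k+1}},
\]
because $b_1\le p$. Hence, for $\varepsilon,\delta>0$, the probability that these passages contain more than $\delta L^2$ exposed letters is at most
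\[
L\,\PP(\tau_1>\varepsilon L^2)+K\sqrt\varepsilon/\delta .
\]
The first term tends to $0$ by \eqref{half}. So the number of exposed letters is $o(L^2)$ in probability. By the ergodic theorem and our assumption, $T_L=o(L^2)$ in probability.

Let $n_L$ be the number of blocks of colour $2$ read by time $T_L$. At that time, burgers outnumber orders by $L-Y^{(2)}_{n_L}$. This count is a simple random walk evaluated at time $T_L$, so it is $o(L)$ in probability. Thus $\PP(Y^{(2)}_{n_L}>0)\to1$. Now $n_L\to\infty$, and $n_L$ is independent of $Y^{(2)}$. We therefore reach a contradiction once we show that $\PP(Y^{(2)}_j<0)$ is bounded below for large $j$.

The step $Y=Y^{(2)}_1$ satisfies $Y\ge-1$. Also $\E Y\le0$, since $\tau_2<\infty$ almost surely. Let $\varphi(r)=\E e^{-rY}$, so that
\[
\varphi(r)-1=\E[e^{-rY}-1+rY]+r\,|\E Y| .
\]
For $\upsilon\ge-1$ we have $e^{-2\upsilon}-1+2\upsilon\le7(e^{-\upsilon}-1+\upsilon)$. So for $0<r\le1$,
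\[
\varphi(2r)\le1+7(\varphi(r)-1)\le\varphi(r)^7 .
\]
Since $\varphi(1)>1$, for large $j$ we can choose $r\le1$ with $\varphi(r)^j=2$. The Paley--Zygmund inequality applied to $e^{-rY_j^{(2)}}$ then gives $\PP(Y_j^{(2)}<0)\ge2^{-7}$. This completes the proof of Theorem~\ref{phases}.

\end{document}
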